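\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spf}{Spf}

\title{Semilinear Schottky curves and finite generation of fundamental groups of rigid analytic varieties}
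\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Riemann existence theorem for quotients of non-archimedean curves by free groups which act semilinearly, through isometric automorphisms of the ground field. We deduce that the \'etale fundamental group of a proper rigid analytic variety over an algebraically closed field of any characteristic is topologically finitely generated, provided that the singular locus of the special fiber of some formal model has a quasi-projective neighborhood. This covers projective reduction and good reduction, and puts no restriction on wild ramification. For normal varieties in characteristic zero the result extends to Zariski open subsets.
\end{abstract}

\tableofcontents

\section{Introduction}
The fundamental group of a compact complex manifold is finitely generated because the manifold can be triangulated. For a proper scheme over an algebraically closed field, Grothendieck proved that the \'etale fundamental group is topologically finitely generated by cutting down to a curve and lifting the curve to characteristic zero \cite[X 2.9]{SGA1}. Neither argument applies to a proper rigid analytic variety $X$. The fundamental group of a disc is not finitely generated if the residue characteristic is positive, and $X$ need not contain any closed curve.

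The group $\pi_1(X)$ is nevertheless the basic object on one side of the $p$-adic Simpson correspondence. For example, W\"urthen \cite{Wu} embeds the vector bundles with numerically flat reduction on a proper seminormal $X$ over $\C_p$ into the representations of $\pi_1(X)$. It is expected that $\pi_1(X)$ is topologically finitely generated (see the introduction of \cite{AHLS}). Scholze proved that the groups $H^i(X,\Z/n)$ are finite for smooth proper $X$ over $\C_p$ \cite{Sch}, and Achinger, H\"ubner, Lara and Stix proved finite generation for the tame quotient \cite{AHLS}. The difficulty lies in the covers which are wildly ramified along the special fiber.

The aim of this article is to treat these covers, in mixed and in equal characteristic, under the following condition.
\begin{itemize}
\item[(Q)] \emph{$X$ has a formal model whose special fiber has a quasi-projective open subscheme containing all its non-smooth points.}
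\end{itemize}
It holds if $X$ has projective reduction, which Hansen and Li \cite{HL} propose as the analogue of the K\"ahler condition. It also holds if $X$ has good reduction, projective or not.

\begin{thm}\label{main}
Let $C$ be a complete algebraically closed non-archimedean field of any characteristic, and let $X$ be a connected proper rigid analytic variety over $C$ which satisfies {\rm (Q)}.
\begin{enumerate}[(i)]
\item The group $\pi_1(X)$ is topologically finitely generated.
\item If $C$ has characteristic $0$ and $X$ is normal, the same holds for every non-empty Zariski open subset of $X$.
\end{enumerate}
\end{thm}

We do not know how to remove (Q), so the expectation for arbitrary proper $X$ is not settled here.

The proof follows Grothendieck's plan with a new kind of curve. A complete intersection curve in the special fiber does not lift to $X$ in general. If it is sufficiently reducible, however, its universal covering tree is unobstructed. No lift of the tree need be invariant under the group $\Gamma$ of deck transformations. But the generic lift is invariant, once $\Gamma$ is allowed to act on its field of definition $L$. We obtain an infinite semistable curve $S$ over $L$, with a semilinear action of a free group and an invariant map to $X$. We call such objects \emph{$\Gamma$-curves} (Definition \ref{gcurve}).

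If $\Gamma$ acts trivially on $L$, the quotient $S/\Gamma$ is a projective curve, as in Schottky uniformization. In general $S/\Gamma$ is not a curve over any field, and there is no algebraic curve to compare it with. Our second result says that it still has the fundamental group of a Riemann surface. By a cover of $S/\Gamma$ we mean a $\Gamma$-equivariant finite \'etale cover of $S$.

\begin{thm}\label{RET}
Let $S$ be the generic fiber of a $\Gamma$-curve over $L$ with dual graph $T$, and assume that $T/\Gamma$ is connected. Let $g$ be the first Betti number of $T/\Gamma$ plus the sum of the genera of its vertices.
\begin{enumerate}[(i)]
\item Assume that $L$ has characteristic $0$. Let $\Pi\subset S(L)$ be a union of $m$ orbits of points specializing to smooth points, at least one on each component. Then $\pi_1((S\setminus\Pi)/\Gamma)$ is a free profinite group of rank $2g+m-1$.
\item In any characteristic, $\pi_1(S/\Gamma)$ is topologically finitely generated.
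\end{enumerate}
\end{thm}

Here is an outline of the proof. We count equivariant $G$-torsors for each finite group $G$. This is easy if the annuli of $S$ are very long compared with $|G|$. One would like to lengthen them, but this need not preserve equivariance, since $\Gamma$ acts on the Hurwitz space through $L$. The key point is that changing one annulus affects the covers only within a bounded distance (Propositions \ref{rigid} and \ref{surgery}). This has two consequences. First, the count is correct for all sufficiently small subgroups of finite index in $\Gamma$. Second, the $G$-torsors form a subshift of finite type. The trace formula for such a subshift determines its number of fixed points from its numbers of points of even period, and this lets us climb back to $\Gamma$. Characteristic $p$ is reduced to characteristic $0$ by untilting.

Several ingredients are borrowed. The analytic input consists of L\"utkebohmert's theorems on covers of annuli \cite{Lu} and the results of Kedlaya and Xiao on radii of convergence \cite{KX}. The extension of covers from an annulus to a disc goes back to Garuti \cite{Ga}, and the trace formula is that of Bowen and Lanford \cite{BoLa}. Chains of subgroups in which each step factors through $\Z$ appear in Agol's work \cite{Ag}. Attaching components in order to make a normal bundle positive is familiar from \cite{GHS}, and the passage to characteristic $0$ is modeled on Deligne's theory of close local fields \cite{De}.

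Section 2 collects what we need about discs and annuli. In section 3 we prove Theorem \ref{RET}. In section 4 we construct a $\Gamma$-curve in $X$ and deduce Theorem \ref{main}.

\section{Preliminaries}
\subsection{Notation}
The letters $C$ and $L$ denote algebraically closed fields which are complete for a non-trivial non-archimedean absolute value. An \emph{extension} of $L$ is a valued extension of the same kind. We regard rigid spaces as Berkovich spaces and write $\cH(x)$ for the completed residue field of a point. Formal models are flat and locally topologically of finite presentation. Throughout, $G$ is a finite group and torsors are finite \'etale. For the semistable reduction of analytic curves we refer to \cite{BL}.

In this section $L$ has characteristic $0$.

\subsection{Covers of discs and annuli}
A cover of an annulus with coordinate $x$ is called \emph{Kummer} if it is a disjoint union of covers of the form $y^m=x$. Kummer covers are equivalent to finite $\hat\Z(1)$-sets. This holds for annuli of any width, including circles and punctured discs, and is compatible with restriction.

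\begin{thm}[{\cite[\S\S 2, 3]{Lu}, see also \cite{DR}}]\label{lut}
For every $n$ there is $\beta\in(0,1)$ such that the following holds over $L$ and all its extensions.
\begin{enumerate}[(i)]
\item A finite \'etale cover of degree $n$ of $\{|x|<1\}$ splits over $\{|x|<\beta\}$.
\item A finite \'etale cover of degree $n$ of $\{\rho<|x|<1\}$, where $\rho\ge0$, is Kummer over $\{\beta^{-1}\rho<|x|<\beta\}$.
\end{enumerate}
Moreover, an algebraic curve over $L$ and its analytification have the same finite \'etale covers.
\end{thm}

\begin{lem}\label{tame}
A $G$-torsor on an annulus which splits over every open disc is Kummer.
\end{lem}
\begin{proof}
We may assume that the annulus is compact. At each type 2 point of the skeleton the torsor splits over all residue discs, so the residual cover is \'etale over $\mathbb G_m$. By semistable reduction, the cover is a disjoint union of annuli away from finitely many such points. Their degrees are prime to the residue characteristic, because the residual covers are separable. Hence the residual covers at the remaining points are tame at $0$ and $\infty$, and so are of the form $y^m=x$. It follows that each connected component of the torsor is an annulus whose degree is prime to the residue characteristic. Such a cover is Kummer.
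\end{proof}

\begin{lem}[cf. \cite{Ga}]\label{cap}
Let $W$ be a $G$-torsor on $\{\rho<|x|<1\}$. There is a $G$-torsor on a Zariski open subset of $\PP^1$ which is isomorphic to $W$ on some annulus $\{\rho'<|x|<\rho''\}$.
\end{lem}
\begin{proof}
Choose a type 2 point $\xi$ of the skeleton near which $W$ is a disjoint union of annuli. The decomposition group $G_\xi$ is an extension of a cyclic group by the wild inertia group, so it is solvable. An isomorphism over $\cH(\xi)$ spreads to a neighborhood of $\xi$. It therefore suffices to show that every homomorphism from the Galois group of $\cH(\xi)$ to a finite solvable group extends to the Galois group of $L(x)$.

Both fields have cohomological dimension at most $1$, so homomorphisms lift along surjections of finite groups. By induction on the derived length we only need that
\[H^1(L(x),A)\to H^1(\cH(\xi),A)\]
is surjective for every finite Galois module $A$. Both sides are right exact in $A$, so we may assume that $A$ is induced from $\mu_m$ on a finite extension of $L(x)$. In this case the claim follows from Kummer theory and weak approximation.
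\end{proof}

\subsection{The radius of convergence in a transversal direction}
Let $V$ be a smooth affinoid curve with Shilov boundary $\partial V$. Each $x\in V$ has a harmonic measure $\mu_x$, which is a probability measure on the finite set $\partial V$, and
\begin{equation}\label{submean}
\varphi(x)\le\sum_{\xi\in\partial V}\mu_x(\xi)\varphi(\xi)
\end{equation}
holds for $\varphi=\log|a|$ with $a\in\cO(V)$. If $x\notin\partial V$, then $\mu_x(\xi)>0$ for all $\xi$ in the closure of the connected component of $x$ in $V\setminus\partial V$ (see \cite[Chapters 2, 3]{Th}).

\begin{prop}\label{radius}
Let $U$ be a smooth curve without boundary, let $\D$ be the closed unit disc with coordinate $s$, and let $f:W\to U\times\D$ be finite \'etale of degree $n$. There is a function $u:U\to[0,-\log\beta]$ with the following properties.
\begin{enumerate}[(i)]
\item Let $x\in U(L)$. If $u(x)=0$, then $W$ splits over $\{x\}\times\{|s|<1\}$. If $W$ splits over $\{x\}\times\D$, then $u=0$ near $x$.
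\item On the skeleton of an annulus in $U$, the function $u$ is convex and piecewise affine, with slopes in $\frac1{n!}\Z$.
\item The inequality \eqref{submean} holds for $\varphi=u$ on every affinoid $V\subset U$.
\end{enumerate}
\end{prop}
\begin{proof}
The derivation $\partial=\partial/\partial s$ acts on $E=f_*\cO_W$. Let $x'\in U\times\D$ be the Gauss point of the fiber over $x$, and let $e^{-u(x)}$ be the generic $\partial$-radius of convergence of $E$ at $x'$ \cite[\S 1.2]{KX}. The bound on $u$ is Theorem \ref{lut} (i), applied to the generic disc.

The first part of (i) is Dwork's transfer theorem. The second holds because a splitting over the compact fiber spreads to nearby fibers. Property (ii) is \cite[Theorem 2.2.6]{KX}, for the annulus over the Gauss completion of $L(s)$ and the derivation $\partial$ of this base field.

For (iii), write $E$ on $V\times\D$ as a direct summand of a free module and choose generators $e_i$. Expand the coordinates of the sections $\partial^me_i/m!$ in powers of $s$, and let $a_{mj}\in\cO(V)$ be all the coefficients which occur. Then
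\[u=\max\Big(0,\ \limsup_{m}\frac1m\sup_j\log|a_{mj}|\Big).\]
Since $\partial V$ is finite, \eqref{submean} is preserved by the operations in this formula.
\end{proof}

\section{Covers of $\Gamma$-curves}
\subsection{Framed torsors}
Let $\Gamma$ be a free group of finite rank which acts on $L$ by isometric automorphisms and fixes a pseudouniformizer $\varpi$.

\begin{defn}\label{gcurve}
A \emph{$\Gamma$-curve} is a strictly semistable formal curve $\cS$ over $\cO_L$, not necessarily quasi-compact, with a semilinear action of $\Gamma$. We require that the generic fiber $S$ is smooth, that the irreducible components of the special fiber are proper, and that $\Gamma$ permutes them freely with finitely many orbits.

A \emph{marking} consists of disjoint $\Gamma$-stable sets $M,\Pi\subset S(L)$ which are finite modulo $\Gamma$ and specialize to smooth points, such that every component receives a point of $M$.
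\end{defn}

Let $T$ be the dual graph. For a vertex $v$ we write $g_v$ for the genus, $d_v$ for the valency, and $M_v,\Pi_v$ for the points specializing to $v$.

A \emph{framed $G$-torsor} is a $G$-torsor on $S\setminus\Pi$ with a chosen point over each point of $M$. It has no non-trivial automorphisms. The group $\Gamma$ acts on the set $\Omega=\Omega_G$ of isomorphism classes, and an invariant class has a unique equivariant structure preserving the framing.

The monodromies of the \'etale paths between points of $M$ generate a subgroup $H\subset G$. It is the smallest subgroup such that the torsor contains a framed $H$-torsor, and this subtorsor is unique. We call the framed torsor \emph{primitive} if $H=G$.

\begin{thm}\label{count}
Assume that $L$ has characteristic $0$ and that all $\Pi_v$ are non-empty. Put
\[r=\sum_{v\in T/\Gamma}\big(2g_v+d_v+|\Pi_v|+|M_v|-2\big).\]
Then $|\Omega_G^\Gamma|=|G|^r$ for every finite group $G$.
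\end{thm}

The proof is completed in section \ref{counting}. Until then we keep these assumptions, fix $G$, and put $n=|G|$. We let $\beta$ be as in Theorem \ref{lut}. We need a description of $S$ in which the annuli can be varied.

\begin{defn}
A \emph{plumbing} consists of the following data.
\begin{itemize}
\item A locally finite graph $T$ without loops.
\item For each vertex $v$, a connected smooth projective curve $Z_v$ over $L$ with disjoint non-empty finite sets $M_v,\Pi_v\subset Z_v(L)$.
\item For each edge $e$ at $v$, an open unit disc in $Z_v$ with coordinate $x_{v,e}$. These discs are disjoint and avoid $M_v\cup\Pi_v$.
\item For each edge $e$, an element $q_e\in L$ with $0<|q_e|<1$.
\end{itemize}
It has \emph{width at least $\ell$} if $-\log|q_e|\ge\ell$ for all $e$.
\end{defn}

Let $U_v$ be the complement in $Z_v$ of $\Pi_v$ and of the discs $\{|x_{v,e}|\le|q_e|\}$. For a subgraph $A$, let $U_A$ be obtained from the $U_v$ with $v\in A$ by gluing along $x_{v,e}x_{w,e}=q_e$ for the edges $e$ of $A$. Let $\Omega(A)$ be the set of classes of framed $G$-torsors on $U_A$. We regard an edge with its two endpoints as a subgraph. As framed torsors have no automorphisms,
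\begin{equation}\label{local}
\Omega(A)=\Big\{\text{compatible families in }\prod_{v\in A}\Omega(v)\times\prod_{e\in A}\Omega(e)\Big\}.
\end{equation}

The formal fibers of the nodes of $\cS$ are open annuli. Choose coordinates on them equivariantly, and close up the tube of each component by discs. This writes $S\setminus\Pi=U_T$ for a $\Gamma$-equivariant plumbing, with $Z_v$ of genus $g_v$. Its width is at least some $\ell>0$, which we now fix.

\subsection{Rigidity}
Fix an integer $R>2+2\,n!\,|\log\beta|/\ell$. Let $T(v,j)$ be the full subgraph on the vertices at distance at most $j$ from $v$.

\begin{prop}\label{rigid}
Let $v$ be a vertex of a plumbing of width at least $\ell$. Let $B$ be a connected smooth curve without boundary, and let $W$ be a $G$-torsor on $U_{T(v,R)}\times B$ with a section over $\{m\}\times B$ for each marked point $m$. Then the class of $W_b$ in $\Omega(T(v,1))$ does not depend on $b\in B(L)$.
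\end{prop}
\begin{proof}
Put $U'=U_{T(v,1)}$.

\emph{Step 1: Discs in $B$.} Let $\D\subset B$ be a closed disc and let $u$ be the function of Proposition \ref{radius}. We claim that $u=0$ on $U'$. Suppose that $u(x)>0$ for some $x\in U'$.

For $2\le j\le R$ define an affinoid $V_j\subset U_{T(v,j)}$ as follows. Cut each annulus leaving $T(v,j)$ at its midpoint. Then remove small open discs, independent of $j$ and not containing $x$, around the punctures and around one point of $M_v$. By Proposition \ref{radius} (i) we may assume that $u$ vanishes at the boundary of the last disc. Let $V_j^\circ$ be the connected open region enclosed by all points of $\partial V_j$, and let $m_j$ be the maximum of $u$ on $\partial V_j$. By \eqref{submean} we have $u\le m_j$ on $V_j$, so $m_j>0$. Since $u$ vanishes at one boundary point, \eqref{submean} also gives $u<m_j$ on $V_j^\circ$.

Let $\xi\in\partial V_j$ satisfy $u(\xi)=m_j$. Then $u$ has positive slope as one approaches $\xi$ from inside. By Proposition \ref{radius} (ii) the slope is at least $1/n!$ on the rest of the annulus beyond $\xi$. As $u$ is bounded, $\xi$ does not belong to a puncture. So it is the midpoint of an annulus of length at least $\ell$, and for $j<R$ we get
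\[m_{j+1}\ge m_j+\frac{\ell}{2\,n!}.\]
Hence $m_R>|\log\beta|$, a contradiction.

The same argument applies over every extension $L'$ of $L$. So for all $x\in U'(L')$ the torsor $W_x$ on $B_{L'}$ splits over every open disc.

\emph{Step 2: Constancy on discs and annuli.} Let $A\subset B$ be an open disc or an open annulus. In the first case put $A'=A$. In the second let $A'\to A$ be the connected Kummer cover of degree $n$. By Step 1 and Lemma \ref{tame}, $W_x$ is trivial on $A'$ for every geometric point $x$ of $U'$.

Let $b,b'\in A'(L)$, and choose a compact subdisc or subannulus containing them. A trivialization of $W_x$ on it spreads to an \'etale neighborhood of $x$, where it gives an isomorphism $W_b\cong W_{b'}$. This isomorphism is independent of the trivialization and respects the framings. The local isomorphisms therefore glue. So the framed torsor $W_b$ on $U'$ has a constant class $W_A$ for $b\in A(L)$.

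\emph{Step 3: Crossing a vertex.} There is a locally finite set of type 2 points of $B$ whose complement is a disjoint union of open discs and annuli. As $B$ is connected, it remains to show that $W_{A_1}=W_{A_2}$ if $A_1$ and $A_2$ are adjacent to the same point $\eta$.

Framed isomorphisms are unique, so it suffices to check this on each connected affinoid $V\subset U'$ containing the marked points. As $L$ is algebraically closed, we may check it over an extension of $L$. Any two extensions of $\cH(\eta)$ embed in a common one. It is therefore enough to show, for $A$ adjacent to $\eta$, that $W_A$ and $W_\eta$ become isomorphic on $V$ over some extension of $\cH(\eta)$.

Choose an affinoid $V'\subset U'$ containing $V$ in its interior, an affinoid neighborhood $B_0$ of $\eta$, and points $b_i\in A(L)\cap B_0$ converging to $\eta$. Let $E$ be the finite \'etale algebra of $\mathrm{Isom}(W_A,W)$ over $V'\times B_0$. Choose finitely many $e_j,e_j^*\in E$ with $y=\sum_j\Tr(ye_j)e_j^*$ for all $y\in E$. The framed isomorphism $W_A\cong W_{b_i}$ corresponds to an idempotent $\epsilon_i$ of trace $1$ in the fiber of $E$ at $b_i$. Its coefficients $\Tr(\epsilon_ie_j)\in\cO(V')$ are bounded by the supremum norm of $e_j$, independently of $i$.

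Let $L^*$ be the field of bounded sequences in $L$ modulo those tending to $0$ along a fixed non-principal ultrafilter. The sequence $(b_i)$ defines a point $b^*\in B(L^*)$ over $\eta$. The restriction $\cO(V')\to\cO(V)$ is a uniform limit of maps of finite rank. Hence bounded sequences in $\cO(V')$ define elements of $\cO(V)\hat\otimes L^*$, compatibly with products. So $(\epsilon_i)$ defines an idempotent of trace $1$ over $V\times\{b^*\}$, which is the required framed isomorphism.
\end{proof}

\subsection{Changing one annulus}
The distance from a vertex to an edge is its distance to the nearest endpoint. Let $A(e)$ and $\partial A(e)$ be the full subgraphs on the vertices at distance at most $R+1$, respectively exactly $R+1$, from $e$.

\begin{prop}\label{surgery}
Let $e$ be an edge of a plumbing of width at least $\ell$, and let $W_0\in\Omega(\partial A(e))$. The number of elements of $\Omega(A(e))$ which restrict to $W_0$ is finite, and it does not change if $q_e$ is replaced by any $t\in L$ with $0<|t|<1$.
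\end{prop}
\begin{proof}
Write $A=A(e)$. Every edge leaving $A$ starts in $\partial A$. Apply Lemma \ref{cap} to $W_0$ on the annulus of each such edge. Cut the annulus at $\rho'$, and use the lemma to continue $W_0$ over the disc $\{|x|<\rho''\}$ with finitely many branch points. Add these branch points to the punctures. We obtain a plumbing with graph $A$, and a framed torsor $\overline W_0$ on its part belonging to $\partial A$. By gluing, the extensions of $W_0$ in the old plumbing correspond bijectively to the extensions of $\overline W_0$ in the new one. This holds for each value $t$ of $q_e$.

As $t$ runs through the punctured open unit disc $\D^*$, the new curves form a smooth proper family from which finitely many disjoint sections are removed. Locally on $\D^*$ this family is algebraic. By \cite[XIII 2.9]{SGA1} and Theorem \ref{lut}, the framed $G$-torsors on its fibers are classified by a finite \'etale cover $B\to\D^*$, which carries a universal torsor.

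For $v\in\partial A$ the ball of radius $R$ around $v$ contains no endpoint of $e$, so the corresponding part of the family is constant. By Proposition \ref{rigid} and \eqref{local}, the restriction of the universal torsor to $\partial A$ is constant on each connected component of $B$. So the extensions of $\overline W_0$ are the points over $t$ of a union of components of $B$. Their number is independent of $t$.
\end{proof}

Call an edge \emph{long} if $|q_e|<\min(\beta^2,e^{-\ell})$. By Theorem \ref{lut} every $G$-torsor is Kummer on the middle circle of a long edge.

\begin{cor}\label{finite}
For every edge $e$ the image of $\Omega(T)\to\Omega(e)$ is finite. The same holds for vertices.
\end{cor}
\begin{proof}
Take an element of $\Omega(T)$. Make the finitely many edges leaving $A(e)$ long, one after the other. By Proposition \ref{surgery} and \eqref{local}, at each step there is a framed torsor on the new plumbing with the same image in $\Omega(e)$. The last one is Kummer on the middle circles of the edges leaving $A(e)$. Cut there and extend it over punctured discs. We get a framed torsor on an algebraic curve which contains $U_e$ and does not depend on the element we started with. There are only finitely many such torsors. A vertex either lies on an edge or is isolated, and in the second case $U_v$ is algebraic.
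\end{proof}

\subsection{Counting invariant torsors}\label{counting}
Call a subgroup of finite index in $\Gamma$ \emph{good} if each of its subgroups $\Delta$ of finite index satisfies
\begin{equation}\label{good}
|\Omega^\Delta|=n^{r[\Gamma:\Delta]}.
\end{equation}

\begin{lem}\label{girth}
A subgroup of finite index is good if its non-trivial elements move every vertex by more than $2R+3$.
\end{lem}
\begin{proof}
The hypothesis passes to subgroups, so it suffices to prove \eqref{good} for a group $\Delta$ satisfying it. Fix an edge $e$. The graphs $A(\delta e)$ for $\delta\in\Delta$ are pairwise disjoint. Let $T'$ be the full subgraph on the vertices at distance at least $R+1$ from all $\delta e$. By \eqref{local}, an element of $\Omega^\Delta$ is the same as an element of $\Omega(T')^\Delta$ together with an extension of its restriction from $\partial A(e)$ to $A(e)$. By Proposition \ref{surgery}, the cardinality of $\Omega^\Delta$ is unchanged if all $q_{\delta e}$ are replaced by a high power of $\varpi$. Treating the orbits of edges in turn, we may assume that all edges are long.

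Now cut along all middle circles. Let $Z_v^\circ$ be the complement in $Z_v$ of $\Pi_v$ and the centers of the $d_v$ discs. By Theorem \ref{lut}, an element of $\Omega^\Delta$ amounts to a framed torsor on $Z_v^\circ$ for each vertex of $T/\Delta$, together with an isomorphism of Kummer torsors for each edge of $T/\Delta$.

Framed torsors on $Z_v^\circ$ are homomorphisms to $G$ from a free group of rank $2g_v+d_v+|\Pi_v|+|M_v|-2$. Since $\Pi_v$ is non-empty, loops around the $d_v$ centers can be taken as part of a basis. Suppose that $g,h\in G$ are the local monodromies at the two ends of an edge. The isomorphisms along this edge are the $k\in G$ with $kgk^{-1}=h^a$. Here $a\in\hat\Z^\times$ is fixed; it accounts for the orientation and for the action of $\Delta$ on roots of unity. There are exactly $n^2$ such triples $(g,h,k)$, as many as there are pairs $(g,h)$. So $|\Omega^\Delta|$ is the product of the numbers of framed torsors on the $Z_v^\circ$, which is \eqref{good}.
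\end{proof}

\begin{lem}\label{climb}
Let $\Gamma''\subset\Gamma'$ be subgroups of finite index with $[\Gamma':\Gamma'']=2$. If $\Gamma''$ is good, so is $\Gamma'$.
\end{lem}
\begin{proof}
Let $\Delta\subset\Gamma'$ be of finite index and not contained in $\Gamma''$. As $\Delta$ is free, the map $\Delta\to\Gamma'/\Gamma''=\Z/2$ lifts to a surjection $\chi:\Delta\to\Z$. Put $\Delta_m=\chi^{-1}(m\Z)$.

The graph $T/\ker\chi$ is locally finite, and $\Z$ acts on it freely with finite quotient. By \eqref{local} and Corollary \ref{finite}, an element of $\Omega^{\ker\chi}$ assigns to each vertex and edge of this graph an element of a finite set, subject only to compatibility between each edge and its endpoints. So $\Omega^{\ker\chi}$ is a subshift of finite type. Hence there is a square matrix $\Theta$ of non-negative integers such that
\[|\Omega^{\Delta_m}|=\Tr(\Theta^m)\qquad\text{for all }m\ge1\]
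(see \cite{BoLa}).

Put $\lambda=n^{r[\Gamma:\Delta]}$. Since $\Delta_{2m}\subset\Gamma''$, we have $\Tr(\Theta^{2m})=\lambda^{2m}$ for all $m\geq1$. So $\Theta$ has exactly one non-zero eigenvalue, counted with multiplicity, and it equals $\pm\lambda$. As $\Tr\Theta\ge0$, we get $|\Omega^\Delta|=\Tr\Theta=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Up to conjugation, only finitely many elements of $\Gamma$ move some vertex by at most $2R+3$. A free group is residually a finite $2$-group. So Lemma \ref{girth} gives a good normal subgroup whose index is a power of $2$. It is joined to $\Gamma$ by a chain of inclusions of index $2$, and Lemma \ref{climb} shows that $\Gamma$ is good.
\end{proof}

\begin{cor}\label{gen0}
In the situation of Theorem \ref{count}, the set $\Omega_G^\Gamma$ contains a primitive element if and only if $G$ can be generated by $r$ elements.
\end{cor}
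\begin{proof}
Let $a(H)$ be the number of primitive elements of $\Omega_H^\Gamma$, and $a'(H)$ the number of generating $r$-tuples of $H$. For every finite group $G$ we have $\sum_{H\subset G}a(H)=|G|^r=\sum_{H\subset G}a'(H)$. By induction $a=a'$.
\end{proof}

\subsection{Positive characteristic}
\begin{prop}\label{gen}
Let $\cS$ be a marked $\Gamma$-curve over a field $L$ of any characteristic. Assume that $\Pi=\emptyset$ and that $T/\Gamma$ has no loops. If $\Omega_G^\Gamma$ contains a primitive element, then $G$ can be generated by $\sum_{v\in T/\Gamma}(2g_v+d_v+|M_v|-1)$ elements.
\end{prop}
\begin{proof}
In characteristic $0$, add one puncture for each vertex of $T/\Gamma$. This does not affect primitivity, so Corollary \ref{gen0} applies.

Now let $L$ have characteristic $p$ and let $W\in\Omega_G^\Gamma$ be primitive. The group $\Gamma$ acts on the ring $A_{\inf}$ of Witt vectors of $\cO_L$ and fixes $[\varpi]$. The curve $\cS$ lifts equivariantly to a flat $(p,[\varpi])$-adic formal scheme $\tilde\cS$ over $A_{\inf}$. To see this, lift a node $xy=q$ to $xy=[q]$, and lift the smooth locus locally. Since $T/\Gamma$ has no loops, every point of $\cS$ has an open neighborhood disjoint from its translates. So the obstructions to gluing the local lifts equivariantly, modulo successive powers of $p$, lie in $H^2$ of sheaves on $|\cS|/\Gamma$. They vanish because this is a noetherian space of dimension one. The marked points lift by smoothness.

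For integers $N>a\ge1$ put
\[\Lambda_a=A_{\inf}\langle p/[\varpi]^a\rangle,\qquad \cO_{L_N}=A_{\inf}/(p-[\varpi]^N).\]
The untilt $L_N$ is complete, algebraically closed and of characteristic $0$ \cite[Chapitre 2]{FF}, and $\Gamma$ acts on it isometrically. There are equivariant maps $\Lambda_a\to\cO_L$ and $\Lambda_a\to\cO_{L_N}$, which agree modulo $[\varpi]^{N-a}$. The base change $\cS_N$ of $\tilde\cS$ to $\cO_{L_N}$ is a marked $\Gamma$-curve with the same numbers $g_v,d_v,|M_v|$. It suffices to find a primitive invariant torsor on the generic fiber of some $\cS_N$.

Let $\Spf A\subset\tilde\cS$ be an affine open and put $A_a=A\hat\otimes\Lambda_a$. The ring $\varinjlim_aA_a$ is henselian along $[\varpi]$, and its completion is $A/p$. By \cite[Proposition 5.4.53]{GR}, these two rings have the same finite \'etale algebras after inverting $[\varpi]$. Modulo $\Gamma$, only finitely many affine opens and overlaps are needed to describe $W$. So $W$ spreads, with its framing and equivariant structure, to a torsor over $\Lambda_a[1/[\varpi]]$ for some $a$. Let $W_N$ be its specialization to $L_N$.

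Suppose that no $W_N$ is primitive. Then there is a subgroup $H\ne G$ such that, for infinitely many $N$, the cover $W_N/H$ has a section through the framing. Over $\Spf A$, choose a finite and finitely presented $A_a$-algebra $E$ whose generic fiber is the spread-out cover $W/H$. The ring $A\otimes\cO_{L_N}$ is integrally closed in its generic fiber, so the section is a map $E\to A\otimes\cO_{L_N}$. It reduces to a map $E\to A/(p,[\varpi]^{N-a})$.

The algebra $E$ is \'etale after inverting $[\varpi]$. By Hensel's lemma in the form of \cite{El}, there is therefore a constant $c$, independent of $N$, with two properties. For large $N$ our map is congruent modulo $\varpi^{N-a-c}$ to a map $E\to A/p$. And two maps $E\to A/p$ which are congruent modulo $\varpi^c$ are equal. By equivariance one constant works for all our affine opens, overlaps and marked points. For large $N$ the resulting local sections of $W/H$ thus glue and pass through the framing. This contradicts the primitivity of $W$.
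\end{proof}

\begin{proof}[Proof of Theorem \ref{RET}]
For (ii), blow up the nodes equivariantly to remove loops from $T/\Gamma$, and choose $M$. A connected torsor on $S/\Gamma$ is primitive for every invariant framing. By Proposition \ref{gen} the finite quotients of $\pi_1(S/\Gamma)$ need a bounded number of generators, which proves the claim.

For (i), let $\pi$ be the group in question and $\mu=|M/\Gamma|$. Then $|\Omega_G^\Gamma|=|\Hom(\pi,G)|\cdot|G|^{\mu-1}$, and $r=2g+m+\mu-2$. So $|\Hom(\pi,G)|=|G|^{2g+m-1}$ for all finite $G$. As in Corollary \ref{gen0}, it follows that $\pi$ has the same finite quotients as the free profinite group of rank $2g+m-1$. A topologically finitely generated profinite group is determined by its finite quotients.
\end{proof}

\section{Fundamental groups of proper rigid analytic varieties}
Let $k$ be the residue field of $C$. We write $X_k$ for the special fiber of a formal model $\cX$ of $X$.

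\subsection{Reductions}
\begin{lem}\label{descent}
Let $X'\to X$ be a surjective morphism of proper rigid spaces, with $X$ connected. If the connected components $X_i$ of $X'$ have topologically finitely generated fundamental groups, so does $X$.
\end{lem}
\begin{proof}
Let $Y\to X$ be a connected $G$-torsor. Choose a connected component $Y_i$ of its pullback to $X_i$, with stabilizer $G_i$. On each of the finitely many connected components of the spaces $X_i\times_XX_j$ choose a geometric point, and an element of $G$ which carries a point of $Y_i$ to a point of $Y_j$ over it. Let $H$ be generated by these elements and the $G_i$. The $H$-torsors $HY_i$ agree on the fiber products, so they descend to an open and closed subset of $Y$. Hence $H=G$, and the number of generators is bounded independently of $Y$.
\end{proof}

Let $Y\to X$ be finite with $Y$ reduced. The rings of power-bounded functions define a formal model of $Y$ which is finite over $\cX$ and has reduced special fiber \cite[\S 6.4]{BGR}. Applied to the normalization of $X$, this construction does not change the smooth locus of $\cX$, so it preserves (Q). By Lemma \ref{descent} we may thus assume that $X$ is normal of dimension $d$ and that $X_k$ is reduced. Proper curves are algebraic, so by \cite[X 2.9]{SGA1} and Theorem \ref{lut} we may assume $d\ge2$.

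Let $U\subset X_k$ be the open subscheme in (Q), which we may take to be non-empty. It is dense, since $X_k$ is connected and $U$ contains all intersections of components. Choose an $\cO_C$-point of $\cX$ through a smooth point of $U$. In case (ii) of Theorem \ref{main}, choose it in the given Zariski open set. Replace $\cX$ by its blow-up along this section and $U$ by its preimage, and let $\mathcal E\cong\PP^{d-1}_{\cO_C}$ be the exceptional divisor. The covers we wish to study remain connected after pullback, and they split over the generic fiber of $\mathcal E$.

By Chow's lemma \cite[I 5.7.14]{RG} there is a reduced projective scheme $P$ with a birational morphism $P\to X_k$ which is an isomorphism over $U$. We normalize $P$ over the smooth locus of $X_k$. Now enlarge $U$ to the largest open set over which $P\to X_k$ is an isomorphism. Then $X_k\setminus U$ lies in the smooth locus and has codimension at least $2$. The set $P_0$ of singular points of $P$ outside $U$ has codimension at least $2$ as well.

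\subsection{An unobstructed tree of curves}
Fix a very ample line bundle $\cO(1)$ on $P$ and an integer $\nu\ge2$, to be chosen below. Let $H_{ij}$, for $1\le i\le d-1$ and $1\le j\le\nu$, be independent generic hyperplane sections. Let $\kappa$ be a separable closure of the field generated over $k$ by their coefficients. Put
\[Z=\bigcap_i\bigcup_jH_{ij}\subset P_\kappa .\]
This is the union of the curves $Z_\alpha=\bigcap_iH_{i\alpha_i}$ for $\alpha\in\{1,\dots,\nu\}^{d-1}$.

By Bertini's theorem, the $Z_\alpha$ are geometrically reduced, avoid $P_0$, and have dense intersection with $U$. Two of them meet exactly when their indices differ in one place. They then meet in $\kappa$-rational nodes which lie over generic points of $P$, and no three of them meet. Consider the connected graph with a vertex for each $\alpha$ and an edge for each of these nodes. Let $\Gamma$ be its fundamental group. Its universal cover defines a tree of curves $\tilde Z$ with a $\Gamma$-action, and a local isomorphism $\tilde Z\to Z$.

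Embed $P$ into $X_k\times\PP^N$ by means of $\cO(\nu)$. This is a regular immersion outside $P_0$. Indeed, over $U$ it is a section of a smooth morphism, and at the remaining points both schemes are smooth. So $Z$ is regularly immersed in $(X_k\times\PP^N)_\kappa$, and its normal bundle $\cN$ fits into an exact sequence
\[0\to\cO_Z(\nu)^{d-1}\to\cN\to\cN_{P}|_Z\to0 .\]
The natural map from the tangent bundle of $\PP^N$ to $\cN_P$ is an isomorphism over $U$. By the Euler sequence, $\cN_P|_Z$ receives a generically surjective map from $\cO_Z(\nu)^{N+1}$.

Up to field extension, the polarized curve $Z_\alpha$ depends neither on $\alpha$ nor on $\nu$. We can therefore choose $\nu$ with $H^1(Z_\alpha,\cO(\nu))=0$. As $\cO(\nu)$ is globally generated, we obtain
\begin{equation}\label{vanish}
H^1(Z_\alpha,\cN|_{Z_\alpha}(-z))=0\quad\text{for every smooth rational point }z\in Z_\alpha .
\end{equation}

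Let $K$ be a complete valued field over $C$ with residue field $\kappa$ and the same value group. The field $\kappa$ is the colimit of the rings $\cO_K/\varpi$, where $\varpi$ runs through the pseudouniformizers of $C$. So for some $\varpi$ the curve $Z$ spreads to a flat, regularly immersed subscheme of $(\cX\times\PP^N)\otimes\cO_K/\varpi$, which is again a union of flat curves glued along sections. Let $\tilde Z_1$ be the corresponding tree. We still write $\cN$ for the normal bundle.

\begin{lem}\label{tree}
There is a free $\cO_K/\varpi$-module $Q$ with an action of $\Gamma$ such that, functorially in the $\cO_K/\varpi$-module $F$,
\[H^0(\tilde Z_1,\cN\otimes F)=\Hom(Q,F),\qquad H^1(\tilde Z_1,\cN\otimes F)=0 .\]
\end{lem}
\begin{proof}
For a vertex $v$ of the tree let $N_v$ be the module of sections of $\cN$ on the corresponding curve. For an edge $e$ let $N_e$ be the fiber of $\cN$ at the node. By \eqref{vanish} and base change, $N_v$ is finite free, it surjects onto $N_e$ for each single edge $e$ at $v$, and $\cN\otimes F$ has no $H^1$ on the individual curves. So the cohomology in question is that of
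\[\prod_vN_v\otimes F\to\prod_eN_e\otimes F .\]
Fix a root. Any other vertex has exactly one edge leading towards the root, so equations can be solved one vertex at a time, moving outwards. This shows that the map is surjective. It also shows that the kernel is $\varprojlim(M_j\otimes F)$ for a surjective system of finite free modules $M_j$. Put $Q=\varinjlim M_j^\vee$. The group $\Gamma$ acts on $Q$ because it acts on the functor which $Q$ represents.
\end{proof}

\begin{prop}\label{lift}
There is a complete valued field $L_0$ over $K$, with an isometric $K$-linear action of $\Gamma$ and with residue field $\kappa'$ purely transcendental over $\kappa$, such that $\tilde Z_{\kappa'}$ lifts to a flat formal curve $\cZ$ over $\cO_{L_0}$ with a semilinear $\Gamma$-action. The given map to $X_k\times\PP^N$ lifts to a $\Gamma$-invariant morphism $\cZ\to\cX\times\PP^N$.
\end{prop}
\begin{proof}
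Let $A$ be a flat $\cO_K$-algebra. By a lift over $A/\varpi^m$ we mean a flat lift of $\tilde Z_1\otimes A/\varpi$ together with its map to $\cX\times\PP^N$. This map is locally a regular immersion. So lifts have no automorphisms, a lift over $A/\varpi^m$ extends locally to $A/\varpi^{m+1}$, and the extensions form a torsor under the sheaf $\cN\otimes A/\varpi$. By Lemma \ref{tree}, global extensions exist and form a torsor under $\Hom(Q,A/\varpi)$.

We construct inductively a completed polynomial $\cO_K$-algebra $A_m$ with an action of $\Gamma$, and a $\Gamma$-invariant lift over $A_m/\varpi^m$. Start with $A_1=\cO_K$. Given $A_m$, choose any extension $Z'$ of the lift to $A_m/\varpi^{m+1}$. For $\gamma$ in a basis of $\Gamma$ write
\[\gamma Z'=Z'+c_\gamma,\qquad c_\gamma\in\Hom(Q,A_m/\varpi).\]
Let $A_{m+1}$ be obtained from $A_m$ by adjoining one variable for each element of a basis of $Q$ and completing. Let $\tau\in\Hom(Q,A_{m+1}/\varpi)$ be the tautological element. Extend $\gamma$ to $A_{m+1}/\varpi$ by
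\[\gamma(\tau(y))=\tau(\gamma y)-c_\gamma(\gamma y)\qquad(y\in Q).\]
Lift the images of the new variables arbitrarily to $A_{m+1}$. This gives an automorphism of $A_{m+1}$, since it is one modulo $\varpi$. As $\Gamma$ is free, we obtain an action. By construction $\gamma\tau=\tau-c_\gamma$, so the lift $Z'+\tau$ is invariant.

The completed union of the $A_m$ is a completed polynomial algebra over $\cO_K$. Its Gauss norm is multiplicative and invariant under $\Gamma$. Let $L_0$ be the completion of its fraction field, and let $\cZ$ be given by the base changes of our lifts.
\end{proof}

Let $L$ be a completed algebraic closure of $L_0$. The action of the free group $\Gamma$ extends to $L$. Let $S'$ be the generic fiber of $\cZ\hat\otimes\cO_L$. It is a reduced curve without boundary, on which $\Gamma$ acts freely and properly discontinuously with compact quotient. Let $S$ be its normalization. Semistable reduction, applied to a compact fundamental domain, shows that $S$ is the generic fiber of a $\Gamma$-curve. We can arrange that $T/\Gamma$ has no loops, and that finitely many given orbits of $L$-points specialize to smooth points. None of these choices depends on a cover of $X$.

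\subsection{Connectedness}
Let $Y$ be connected and normal, and let $Y\to X$ be finite and surjective. Let $\cY\to\cX$ be the finite model with reduced special fiber $Y_k$.

\begin{lem}\label{hartogs}
The complement of a closed subset of codimension at least $2$ in $Y_k$ is connected.
\end{lem}
\begin{proof}
It suffices to show that idempotents extend over the tube of such a subset. This is local, so let $\Spf A\subset\cY$ be affine and choose a Noether normalization $\cO_C\langle x_1,\dots,x_d\rangle\to A$. We may enlarge the subset to the preimage of a closed subset of codimension at least $2$ in $\mathbb A^d_k$. Analytic functions on the polydisc extend over the tube of the latter, since its ideal contains a regular sequence of length $2$. The normal ring $A[1/\varpi]$ is a reflexive module over the Tate algebra, so it is the kernel of a map between finite free modules. Hence its sections extend as well.
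\end{proof}

Fix $\alpha$, and let $Z^\circ$ be obtained from $Z_\alpha\cap U$ by removing the points on the other curves $Z_{\alpha'}$. Choose a copy of $Z^\circ$ in $\tilde Z$. Let $\cZ^\circ\subset\cZ$ be the corresponding formal open subscheme, and let $S^\circ\subset S'$ be its generic fiber over $L$.

\begin{prop}\label{conn}
If $Y$ splits over the generic fiber of $\mathcal E$, then $S^\circ\times_XY$ is connected.
\end{prop}
\begin{proof}
We first consider $Y'=Z^\circ\times_{X_k}Y_k$. Let $Y_U$ be the preimage of $U$ in $Y_k$. The incidence scheme of points of $Y_U$ and $(d-1)$-tuples of linear forms vanishing at their image is a vector bundle over $Y_U$, so it is reduced. The scheme $Y'$ is open in a separable base change of its generic fiber. Hence $Y'$ is reduced.

By Bertini's irreducibility theorem \cite[I 6.3]{Jo}, each irreducible component of $Y_U$ contributes a geometrically irreducible curve to $Y'$. If two components meet in dimension $d-1$, the corresponding curves meet. So $Y'$ is geometrically connected by Lemma \ref{hartogs}.

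Locally, $\cZ^\circ$ is cut out in $(\cX\times\PP^N)\hat\otimes\cO_{L_0}$ by lifts of $N$ equations for the graph of $U\to\PP^N$ and of $d-1$ generic linear forms. These form a regular sequence on $(Y_U\times\PP^N)_{\kappa'}$ as well. So $\cZ^\circ\times_{\cX}\cY$ is flat over $\cO_{L_0}$. Its special fiber $Y'_{\kappa'}$ is reduced and connected, so its generic fiber over $L_0$ is connected.

Finally, $Z^\circ$ meets the special fiber of $\mathcal E$ transversally in a $\kappa$-point. This lifts to an $\cO_{L_0}$-point of $\cZ^\circ$ which maps to $\mathcal E$, and $Y$ splits over its generic point. A connected rigid space with a rational point is geometrically connected, which proves the claim.
\end{proof}

\subsection{Finite generation}
\begin{proof}[Proof of Theorem \ref{main}]
(i) Choose a $\Gamma$-curve with generic fiber $S$, and a marking with $\Pi=\emptyset$ such that $M$ contains all points over singular points of $S'$. Let $Y\to X$ be a connected $G$-torsor which splits over the generic fiber of $\mathcal E$. The map $S\to X$ is $\Gamma$-invariant, so $W=S\times_XY$ is equivariant. Choose an invariant framing which takes the same value at points with the same image in $S'$.

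Suppose that $W$ contains a framed $H$-torsor. By the choice of framing it descends to an open and closed subset of $S'\times_XY$. Proposition \ref{conn} then gives $H=G$. So $W$ is primitive, and Proposition \ref{gen} bounds the number of generators of $G$ independently of $Y$.

(ii) Let $D\subset X$ be the complement of the open set. A connected $G$-torsor on $X\setminus D$ extends to a finite cover $Y\to X$, with $Y$ normal and connected and $Y/G=X$ \cite[Theorem 1.6]{Ha}. We consider those which split over the generic fiber of $\mathcal E$. The generic points of $\tilde Z$ map to generic points of $X_k$, so no irreducible component of $S'$ maps into $D$. Hence the preimage of $D$ in $S$ is finite modulo $\Gamma$.

Choose a marking in which $\Pi$ contains this preimage and meets every component, and in which $M$ contains the remaining points over singular points of $S'$. Frame the torsor as in (i). Its minimal framed subtorsor is invariant and primitive. By Corollary \ref{gen0}, the group $H$ of this subtorsor has a number of generators which is bounded independently of $Y$.

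Let $F\subset S^\circ$ be the finite preimage of $D$, and put $Y^\circ=S^\circ\times_XY$. The $H$-torsor descends to $S^\circ\setminus F$. Let $Y_H$ be its closure in $Y^\circ$. Let $x\in F$. As $Z^\circ$ is generic, the image of $x$ in $X$ specializes to a point of $X_k$ of transcendence degree at least $d-1$. So it lies over a prime of height one in an affinoid algebra of $X$. Since the characteristic is $0$, the fiber of $Y^\circ$ over $x$ is therefore of the form $G/I_x$ with $I_x$ cyclic.

The fiber of $Y_H$ over $x$ consists of at most $b_x$ orbits of $H$, where $b_x$ is the number of branches of $S^\circ$ at $x$. Adding $b_x$ generators for each $x\in F$, we obtain a subgroup $H'$ such that each of these fibers lies in one $H'$-orbit, and such that the stabilizers in $G$ of its points lie in $H'$. The translates of $H'Y_H$ by representatives of $G/H'$ are then closed and disjoint, and they cover $Y^\circ$. By Proposition \ref{conn} we get $H'=G$.
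\end{proof}

By Lemma \ref{descent}, part (i) also holds for every connected proper rigid space which is the image of one satisfying (Q). We end with some direct consequences.

\begin{cor}
Let $X$ be a connected proper rigid analytic variety over $C$ satisfying {\rm (Q)}. There is an integer $r$ with the following properties.
\begin{enumerate}[(i)]
\item For every $n$, the space $X$ has at most $(n!)^r$ finite \'etale covers of degree $n$.
\item For every finite field $\mathbb F$, of any characteristic, and every $\mathbb F$-local system $\mathbb L$ on $X$, we have $\dim H^1_{\text{\rm\'et}}(X,\mathbb L)\le r\cdot\operatorname{rank}\mathbb L$.
\item If $C=\C_p$ and $X$ is seminormal, the tensor category of vector bundles with numerically flat reduction on $X$ embeds fully faithfully into the finite-dimensional $\C_p$-representations of the free group on $r$ generators.
\end{enumerate}
\end{cor}
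\begin{proof}
Choose $r$ topological generators of $\pi_1(X)$. Continuous homomorphisms and continuous cocycles are determined by their values on them, which gives (i) and (ii). For (iii), compose the fully faithful functor of \cite[Theorem 1.1]{Wu} with the restriction to the dense subgroup which they generate.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{AHLS26}

\bibitem[AHLS26]{AHLS}
P.~Achinger, K.~H\"ubner, M.~Lara, and J.~Stix.
\newblock Tame fundamental groups of rigid spaces.
\newblock arXiv:2608.12601, 2026.

\bibitem[Ago08]{Ag}
I.~Agol.
\newblock Criteria for virtual fibering.
\newblock {\em J. Topol.}, 1:269--284, 2008.

\bibitem[BGR84]{BGR}
S.~Bosch, U.~G\"untzer, and R.~Remmert.
\newblock {\em Non-Archimedean analysis}.
\newblock Springer, 1984.

\bibitem[BL85]{BL}
S.~Bosch and W.~L\"utkebohmert.
\newblock Stable reduction and uniformization of abelian varieties I.
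\newblock {\em Math. Ann.}, 270:349--379, 1985.

\bibitem[BoL70]{BoLa}
R.~Bowen and O.~E. Lanford III.
\newblock Zeta functions of restrictions of the shift transformation.
\newblock {\em Proc. Sympos. Pure Math.}, 14:43--49, 1970.

\bibitem[Del84]{De}
P.~Deligne.
\newblock Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$.
\newblock In {\em Repr\'esentations des groupes r\'eductifs sur un corps local}, pages 119--157. Hermann, 1984.

\bibitem[DR79]{DR}
B.~Dwork and P.~Robba.
\newblock On natural radii of $p$-adic convergence.
\newblock {\em Trans. Amer. Math. Soc.}, 256:199--213, 1979.

\bibitem[Elk73]{El}
R.~Elkik.
\newblock Solutions d'\'equations \`a coefficients dans un anneau hens\'elien.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 6:553--603, 1973.

\bibitem[FF18]{FF}
L.~Fargues and J.-M. Fontaine.
\newblock Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique.
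\newblock {\em Ast\'erisque}, 406, 2018.

\bibitem[GR03]{GR}
O.~Gabber and L.~Ramero.
\newblock {\em Almost ring theory}.
\newblock Lecture Notes in Math. 1800. Springer, 2003.

\bibitem[Gar96]{Ga}
M.~Garuti.
\newblock Prolongement de rev\^etements galoisiens en g\'eom\'etrie rigide.
\newblock {\em Compositio Math.}, 104:305--331, 1996.

\bibitem[GHS03]{GHS}
T.~Graber, J.~Harris, and J.~Starr.
\newblock Families of rationally connected varieties.
\newblock {\em J. Amer. Math. Soc.}, 16:57--67, 2003.

\bibitem[SGA1]{SGA1}
A.~Grothendieck and M.~Raynaud.
\newblock {\em Rev\^etements \'etales et groupe fondamental}.
\newblock Lecture Notes in Math. 224. Springer, 1971.

\bibitem[Han20]{Ha}
D.~Hansen.
\newblock Vanishing and comparison theorems in rigid analytic geometry.
\newblock {\em Compos. Math.}, 156:299--324, 2020.

\bibitem[HL20]{HL}
D.~Hansen and S.~Li.
\newblock Line bundles on rigid varieties and Hodge symmetry.
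\newblock {\em Math. Z.}, 296:1777--1786, 2020.

\bibitem[Jou83]{Jo}
J.-P. Jouanolou.
\newblock {\em Th\'eor\`emes de Bertini et applications}.
\newblock Progr. Math. 42. Birkh\"auser, 1983.

\bibitem[KX10]{KX}
K.~S. Kedlaya and L.~Xiao.
\newblock Differential modules on $p$-adic polyannuli.
\newblock {\em J. Inst. Math. Jussieu}, 9:155--201, 2010.

\bibitem[L\"ut93]{Lu}
W.~L\"utkebohmert.
\newblock Riemann's existence problem for a $p$-adic field.
\newblock {\em Invent. Math.}, 111:309--330, 1993.

\bibitem[RG71]{RG}
M.~Raynaud and L.~Gruson.
\newblock Crit\`eres de platitude et de projectivit\'e.
\newblock {\em Invent. Math.}, 13:1--89, 1971.

\bibitem[Sch13]{Sch}
P.~Scholze.
\newblock $p$-adic Hodge theory for rigid-analytic varieties.
\newblock {\em Forum Math. Pi}, 1:e1, 2013.

\bibitem[Thu05]{Th}
A.~Thuillier.
\newblock {\em Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}.
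\newblock Thesis, Universit\'e de Rennes 1, 2005.

\bibitem[W\"ur19]{Wu}
M.~W\"urthen.
\newblock Vector bundles with numerically flat reduction on rigid analytic varieties and $p$-adic local systems.
\newblock arXiv:1910.03727, 2019.

\end{thebibliography}
\end{document}
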